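# Large-amplitude solitary water waves with surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct solitary waves of large amplitude for the irrotational capillary–gravity water wave problem in finite depth. Earlier constructions were restricted to small amplitude. If the Bond number satisfies $B\ge 1/2$, there is a wave of depression for every Froude number $0<F<1$, and its trough approaches the bed as $F\to0$. If $4/\pi^2\le B<1/2$, the branch of waves overturns and then traps a bubble of air. We also determine exactly the parameters for which there is a symmetric wave of depression with monotone profile and monotone surface speed. The proof combines the flow-force compactness argument that Akers and Walsh use for gravity waves with a new invariant cone, which replaces the maximum principle.

## 1. Introduction

### 1.1 The problem

Consider a steady, two-dimensional, irrotational wave of speed $c$ on water of unit density and undisturbed depth $H$, with gravity $g$ and surface tension $\sigma$. Put

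$$F=\frac{c}{\sqrt{gH}},\qquad B=\frac{\sigma}{gH^2},\qquad \alpha=\frac1{F^2},\qquad \beta=\frac B{F^2},$$

and choose units with $H=c=1$.

We use Levi-Civita's variables. The complex potential $\zeta=\phi+i\psi$ ranges over the strip $S=\{0<\psi<1\}$. The complex velocity is $e^{\omega}$, where $\omega=\tau-i\theta$. Thus $e^\tau$ is the speed, $\theta$ is the direction of the flow, and

$$\tau_\phi=-\theta_\psi,\qquad \tau_\psi=\theta_\phi .$$

The position is $z=x+iy=\int_0^\zeta e^{-\omega}$. Functions of $\phi$ alone denote traces on the surface $\psi=1$, and a prime denotes $d/d\phi$. The *depression* of the surface, positive downward, is

$$\eta(\phi)=1-y(\phi,1)=1-\int_0^1e^{-\tau}\cos\theta\,d\psi,\qquad \eta'=-e^{-\tau}\sin\theta. \tag{1.1}$$

The curvature of the surface is $e^\tau\theta'$. Bernoulli's condition $\frac12(e^{2\tau}-1)-\alpha\eta=\beta e^\tau\theta'$ therefore reads

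$$\beta\theta'=\sinh\tau-\alpha\eta e^{-\tau}. \tag{1.2}$$

A **solitary wave** is a function $\omega\not\equiv0$ that is holomorphic in $S$, smooth on $\bar S$ and real on $\psi=0$, tends to zero uniformly with all its derivatives as $|\phi|\to\infty$, and satisfies (1.2). We call it:

- **physical** if $z$ is injective on $\bar S$, so that it gives a classical solution of the free-boundary Euler equations;
- **overhanging** if it is physical and $\cos\theta<0$ somewhere on the surface;
- **monotone** if $\tau$ is even in $\phi$, $\theta$ is odd in $\phi$, and $0<\theta(\phi)<\pi$ and $\tau'(\phi)<0$ for $\phi>0$.

A monotone wave is a symmetric wave of depression. Away from its single trough the surface rises strictly and the surface speed falls strictly. We write $h_0=1-\eta(0)$ for the depth of water under the trough.

### 1.2 Previous results

Without surface tension, large solitary waves were constructed by Amick and Toland [5]. The theory was extended to vorticity by Wheeler [20], to stratification by Chen, Walsh and Wheeler [9], and to discontinuous vorticity by Akers and Walsh [1].

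With surface tension, all the existence theorems for irrotational solitary waves that I know of concern small amplitude.

- For $\beta>1/3$ and $\alpha-1>0$ sufficiently small, waves of depression were constructed by Kirchgässner [16] and by Amick and Kirchgässner [4]. Buffoni [7] and Groves [13] gave other constructions.
- Other small waves exist for weak surface tension (Iooss and Kirchgässner [15]) and near $(\alpha,\beta)=(1,1/3)$ (Buffoni, Groves and Toland [8]).

Large waves of depression were computed by Hunter and Vanden-Broeck [14] in 1983. Their numerical work anticipates the picture in Theorem 2.

The obstacle to a proof is that the curvature term defeats the usual maximum principle argument for monotonicity. It persists in recent work on capillary–gravity waves carrying vortices. Slease, Walsh and Zhong [19] give it as their reason for not pursuing global continuation, and the global theorem of Du and Zou [11] retains loss of compactness as an alternative.

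Overhanging *periodic* capillary–gravity waves were constructed in [2]. Overhanging solitary gravity waves *with vorticity* were constructed in [10].

### 1.3 New results

The linearised problem has a solution proportional to $e^{-\mu\phi}$ when $D_\beta(\mu)=\alpha$, where

$$D_\beta(\mu)=\beta\mu^2+\mu\cot\mu,\qquad D_\beta(0)=1 .$$

Define

$$\mathcal R=\Big\{(\alpha,\beta):\ \beta>0,\quad 1<\alpha\le\max_{0\le\mu\le\pi/2}D_\beta(\mu)\Big\}.$$

Since $D_\beta(\pi/2)=\pi^2\beta/4$, this region contains all parameters with $B\ge4/\pi^2$ and $0<F<1$.

**Theorem 1.** *Let $\alpha,\beta>0$. A monotone solitary wave exists if and only if $(\alpha,\beta)\in\mathcal R$. Every monotone wave satisfies*

$$F^2<h_0\le CF^2,\qquad 2\sqrt B\,\sin\frac{|\theta(\phi)|}{2}<\eta(\phi), \tag{1.3}$$

*where $C$ is an absolute constant. If $(1-F^2)^2\le2B$, the wave is physical and its surface is a graph. This holds in particular if $B\ge1/2$ or $\beta\le1/2$.*

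**Theorem 2.** *Fix $B\ge4/\pi^2$, and give pairs $(F,\omega)$ the topology of $\mathbb R\times C_0(\bar S)$.*

*(a) There is a connected set, consisting of the uniform flow $(1,0)$ and of monotone waves, that contains a wave for every $F\in(0,1)$.*

*(b) Parametrise the right half of the surface by arclength $s$ from the trough. As $F\to0$, the surfaces of monotone waves converge locally uniformly in $s\in[0,\infty)$ to the static meniscus*

$$\eta_*(s)=2\sqrt B\,\operatorname{sech}\Big(\frac s{\sqrt B}+\lambda\Big),\qquad x_*(s)=\int_0^s\Big(1-\frac{\eta_*^2}{2B}\Big),$$

*where $\lambda>0$ and $\cosh\lambda=2\sqrt B$. This curve meets the bed at the angle $\arccos\big(1-\frac1{2B}\big)$.*

*(c) If $B<1/2$, there is a connected set, consisting of $(1,0)$ and of physical monotone waves, that contains overhanging waves. Its closure contains a smooth wave whose two sides touch above the trough and enclose a bubble.*

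**Theorem 3.** *If $\alpha>\sup_{0\le\mu<\pi}D_\beta(\mu)$, then $\eta$ changes sign for every solitary wave, symmetric or not. This applies whenever $0<B<4/\pi^2$ and $F^2=2B$.*

Both thresholds are therefore sharp. Equation (1.2) has waves of depression for all $F\in(0,1)$ exactly when $B\ge4/\pi^2$. It has physical monotone waves for all $F\in(0,1)$ exactly when $B\ge1/2$. We make no claim about uniqueness or stability.

### 1.4 Method

We take from Akers and Walsh [1, §6.1], who follow Wheeler [20], the following idea. A bounded family of monotone waves can lose compactness only by developing a long plateau. The plateau would be a second laminar flow with the same Bernoulli constant and flow force as the flow at infinity, and no such flow exists.

To use this idea with surface tension, we need a new source of monotonicity. It is the condition

$$-\theta''+\kappa^2\theta\ge0\quad\text{for }\phi>0,$$

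where $\kappa$ is the linear decay rate. This condition defines a cone that is preserved by a fixed point form of the full nonlinear problem. We also use the flow force to bound the slope and to prevent curvature from concentrating at the trough.

Three further ideas have precedents. The use of the fixed point index in cones for solitary waves goes back to Benjamin, Bona and Bose [6]. The function $\Phi$ in Section 3 is an irrotational form of the flow force flux function of Kozlov, Lokharu and Wheeler [17]. The number $4/\pi^2$ appears as the threshold for positivity of a linear kernel in the Whitham model, in work of Ehrnström, Johnson, Maehlen and Remonato [12].

## 2. Preliminaries

### The parameter region

The expansion
$$\mu\cot\mu=1-\sum_{n\ge1}\frac{2\mu^2}{n^2\pi^2-\mu^2}$$
shows that $D_\beta$ is a strictly concave function of $\mu^2\in[0,\pi^2)$, with slope $\beta-\frac13$ at $0$. Hence $\beta>1/3$ on $\mathcal R$. Since $D_\beta'(\pi/2)=\pi(\beta-\frac12)$, there are two cases on $\mathcal R$:

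- if $\beta\ge\frac12$, then $\alpha\le\pi^2\beta/4$;
- if $\frac13<\beta\le\frac12$, then $\alpha\le\sup_{[0,\pi)}D_{1/2}=\pi^2/8$.

In both cases

$$\beta>\tfrac13,\qquad \alpha\le4\beta,\qquad (1-\alpha^{-1})\sqrt{\alpha/\beta}\le\pi/2. \tag{2.1}$$

For $(\alpha,\beta)\in\mathcal R$, let $\kappa\in(0,\pi/2]$ be the first positive root of $D_\beta=\alpha$. It depends continuously on $(\alpha,\beta)$. Indeed, a limit $\kappa_*$ of first roots is a root with $D_\beta\le\alpha$ on $[0,\kappa_*]$, and strict concavity then excludes a smaller root.

### The Dirichlet–Neumann operator

The bounded harmonic function in $S$ with boundary values $0$ on the bed and $u$ on the surface is $\Pi_\psi*u$, where

$$\Pi_\psi(\phi)=\frac{\sin\pi\psi}{2(\cosh\pi\phi+\cos\pi\psi)},\qquad \widehat\Pi_\psi(k)=\frac{\sinh k\psi}{\sinh k}.$$

Its $\psi$-derivative at $\psi=1$ is $\Lambda u$, where $\Lambda$ has symbol $k\coth k$. For $u\in C_b^2(\mathbb R)$, differentiating the Poisson formula gives

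$$\Lambda u(\phi)=u(\phi)+\int_0^\infty J(s)\big[2u(\phi)-u(\phi+s)-u(\phi-s)\big]ds, \tag{2.2}$$

where

$$J(s)=\frac{\pi}{4\sinh^2(\pi s/2)}\le\frac1{\pi s^2}.$$

By analytic continuation, (2.2) sends $e^{\ell\phi}$ to $(\ell\cot\ell)e^{\ell\phi}$ for real $|\ell|<\pi$.

### Physical waves

**Lemma 2.1.** *A monotone wave with $h_0>0$ and $x(\phi)>0$ for all $\phi>0$ is physical.*

*Proof.* On the surface, $x$ is odd, while $y$ is even, positive, and strictly increasing for $\phi>0$. So the surface is a simple curve above the bed. On the bed $x_\phi>0$.

Since $dz/d\zeta\to1$ uniformly, $z$ is injective on each of two far half-strips, and $x\to\pm\infty$ uniformly as $\phi\to\pm\infty$. Thus $z$ is injective on the boundary of every sufficiently long rectangle $[-n,n]\times[0,1]$. By the argument principle it is injective on the rectangle. ∎

## 3. A priori estimates

The index computation will use the forced equation

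$$\beta\theta'=\sinh\tau-\alpha\eta e^{-\tau}+\beta t\,p(\phi),\qquad p(\phi)=e^{-\phi^2},\quad t\ge0. \tag{3.1}$$

Call $\omega$ **admissible** if it satisfies the definition of a monotone wave with (3.1) in place of (1.2), and with $\theta\le\pi$ in place of $\theta<\pi$.

For such $\omega$, put $\tau_0=\tau(0,1)$, $q_0=e^{\tau_0}$ and $\eta_0=\eta(0)$. The function $\eta$ is positive, even, and nonincreasing for $\phi>0$. Even reflection across the bed and the maximum principle give $0<\tau\le\tau_0$ on $\bar S$.

Define the harmonic function

$$\Phi=\operatorname{Im}\int_0^\zeta(2\cosh\omega-2).$$

It vanishes on the bed and at infinity, and

$$\Phi_\phi=-2\sinh\tau\sin\theta,\qquad \Phi_\psi=2\cosh\tau\cos\theta-2 .$$

When $t=0$, the next identity expresses conservation of flow force.

**Lemma 3.1.** *Let $\alpha,\beta>0$ and let $\omega$ be admissible. For $\phi\ge0$,*

$$0<\Phi(\phi)=\alpha\eta^2-2\beta(1-\cos\theta)-2\beta t\int_\phi^\infty p\sin\theta. \tag{3.2}$$

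*Moreover $1/\alpha<h_0<1$ and $2\sqrt B\sin(|\theta|/2)<\eta$. If $(\alpha,\beta)\in\mathcal R$, then $|\theta|<\gamma:=3\pi/5$.*

*Proof.* We have $\Phi(\phi)=2\int_\phi^\infty\sinh\tau\sin\theta>0$. Substituting for $\sinh\tau$ from (3.1) and using (1.1) gives (3.2). In particular $4\beta\sin^2(\theta/2)<\alpha\eta^2$.

On the axis $\phi=0$ we have $\theta=0$, so $h_0=\int_0^1e^{-\tau}d\psi\in(0,1)$. Since $\omega$ is not constant, $\tau$ is not constant on the axis. The Cauchy–Schwarz inequality therefore gives

$$\alpha\eta_0^2\ge\Phi(0)=\int_0^1(e^\tau+e^{-\tau}-2)\,d\psi>\frac1{h_0}+h_0-2=\frac{\eta_0^2}{h_0}.$$

Thus $h_0>1/\alpha$ and $\eta<1-1/\alpha$. On $\mathcal R$, (2.1) now yields $\sin(|\theta|/2)<\pi/4<\sin(3\pi/10)$. ∎

**Lemma 3.2.** *There is an absolute constant $C_0$ such that every admissible $\omega$ with $(\alpha,\beta)\in\mathcal R$ satisfies*

$$q_0\le C_0\beta(1+t),\qquad |\theta_\phi|=|\tau_\psi|\le C_0(1+t)\ \text{ on }\bar S.$$

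*Proof.* Put $L=q_0/(2\beta)+t$. By (3.1) and (2.1), $-4\le\theta'\le L$. Hence, for $s\ge0$,

$$0\le\theta(s)\le\min(Ls,\gamma),\qquad 0\le\eta_0-\eta(s)\le\min(s,Ls^2)\le L^{1/2}s^{3/2}.$$

The forcing term in (3.2) makes a nonpositive contribution to $\Phi(0)-\Phi(s)$. Therefore

$$\Phi(0)-\Phi(s)\le2\alpha L^{1/2}s^{3/2}+2\beta\big(1-\cos\min(Ls,\gamma)\big).$$

Now $\Lambda\Phi(0)=\Phi_\psi(0,1)=q_0+q_0^{-1}-2$, and $\Phi$ is even with $\Phi(0)\le\alpha$. Formula (2.2) gives

$$q_0-2\le\alpha+C\alpha L^{1/2}+\frac{4\beta}{\pi}\int_0^\infty\frac{1-\cos\min(Ls,\gamma)}{s^2}\,ds,$$

with $C$ absolute. After integration by parts, the last integral equals $L\int_0^\gamma u^{-1}\sin u\,du$. Furthermore,

$$\int_0^\gamma\frac{\sin u}{u}\,du\le\gamma-\frac{\gamma^3}{18}+\frac{\gamma^5}{600}<1.553<0.99\cdot\frac\pi2 .$$

Substitute $q_0=2\beta(L-t)$, divide by $2\beta$, and use (2.1). This gives

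$$L\le t+5+2CL^{1/2}+0.99L.$$

So $L\le C'(1+t)$ with $C'$ absolute, which bounds $q_0$ and $|\theta'|$. The maximum principle for $\theta_\phi$ extends the latter bound to $\bar S$. ∎

**Lemma 3.3.** *Every monotone wave with $(\alpha,\beta)\in\mathcal R$ satisfies $h_0\le C/\alpha$, with $C$ absolute.*

*Proof.* If $\beta\le\cosh C_0$, this follows from $h_0<1$ and $\alpha\le4\beta$. Suppose that $\beta>\cosh C_0$. Then

$$\sup\theta'\le\min(C_0,\ \beta^{-1}\sinh\tau_0)\le\tau_0,$$

as one sees by treating $\tau_0\ge C_0$ and $\tau_0<C_0$ separately. By the maximum principle $\tau_\psi=\theta_\phi\le\tau_0\psi$, so $\tau\ge\tau_0/2$ on the axis. Hence

$$\eta_0\ge1-q_0^{-1/2}\ge\tfrac12(1-q_0^{-1}).$$

On the other hand, integrating along the axis,

$$\alpha\eta_0^2=\Phi(0)=\int_0^1(e^\tau-1)(1-e^{-\tau})\,d\psi\le(q_0-1)\eta_0 .$$

Together these inequalities give $q_0\ge\alpha/2$. Finally, $|\tau_\psi|\le C_0$ implies $h_0\le e^{C_0}/q_0\le 2e^{C_0}/\alpha$. ∎

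## 4. The invariant cone

Fix a compact set $Q\subset\mathcal R$ and a number $0<\nu<\min_Q\kappa$. Let $X_\nu$ be the Banach space of odd continuous functions with

$$\|f\|=\sup_\phi e^{\nu|\phi|}|f(\phi)|<\infty,$$

and let $\mathcal K=\{f\in X_\nu: f\ge0\text{ on }(0,\infty)\}$.

Suppose that a kernel $j$ is positive, even, and strictly decreasing in $|\phi|$, with $\int je^{\nu\phi}<\infty$. Since $|f|\le\|f\|e^{\pm\nu\phi}$, convolution with $j$ has norm at most $\int je^{\nu\phi}$ on $X_\nu$. Also

$$(j*f)(\phi)=\int_0^\infty[j(\phi-s)-j(\phi+s)]f(s)\,ds.$$

So if $f\in\mathcal K\setminus\{0\}$, then $j*f>0$ on $(0,\infty)$.

For $(\alpha,\beta)\in Q$, these remarks apply to the convolution operators $G$ and $P$ with respective kernels

$$\frac{e^{-\kappa|\phi|}}{2\kappa}\qquad\text{and}\qquad\int_0^1\Pi_\psi(\phi)\frac{\sin\kappa\psi}{\sin\kappa}\,d\psi .$$

Both kernels depend continuously on $\kappa$ in $L^1(e^{\nu|\phi|}d\phi)$. Their symbols are

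$$\widehat G=\frac1{k^2+\kappa^2},\qquad \widehat P=\frac{k\coth k-\kappa\cot\kappa}{k^2+\kappa^2}.$$

Consequently

$$\Lambda G=(\kappa\cot\kappa)\,G+P. \tag{4.1}$$

Because $\kappa\le\pi/2$, we have $\kappa\cot\kappa\ge0$, so $\Lambda G$ preserves $\mathcal K$. Because $\kappa$ is the first root,

$$\|P\|\le\widehat P(i\nu)=\beta-\frac{\alpha-D_\beta(\nu)}{\kappa^2-\nu^2}<\beta .$$

Hence $(\beta-P)^{-1}=\sum_{n\ge0}\beta^{-n-1}P^n$ is bounded, preserves $\mathcal K$, and is norm-continuous on $Q$.

For $f\in\mathcal K$ with $\sup Gf\le\pi$, define

$$\theta=Gf,\qquad w=\Lambda\theta,\qquad \tau=\int_\phi^\infty w,\qquad \eta=\int_\phi^\infty e^{-\tau}\sin\theta .$$

Then $\theta,w\in\mathcal K$, while $\tau$ and $\eta$ are even and nonnegative. Put

$$N(f)=\big(\cosh\tau-1+\alpha\eta e^{-\tau}\big)w+\alpha\big(\theta-e^{-2\tau}\sin\theta\big).$$

The key point is that **both terms of $N(f)$ lie in $\mathcal K$**. So does $-p'$. Therefore

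$$T_t(f)=(\beta-P)^{-1}\big(N(f)-\beta tp'\big)\in\mathcal K\qquad(t\ge0).$$

**Lemma 4.1.** *The map $(\alpha,\beta,t,f)\mapsto T_t(f)$ is continuous and takes bounded sets to relatively compact sets. Uniformly on $Q$, $\|T_0(f)\|=O(\|f\|^2)$ as $f\to0$. Every nonzero fixed point of $T_t$ gives an admissible solution of (3.1).*

*Proof.* Each of $\theta,w,\tau,\eta$ is bounded in absolute value by $C\|f\|e^{-\nu|\phi|}$. Moreover,

$$|N(f)|\le C(\tau+\eta+\theta^2)(|w|+|\theta|), \tag{4.2}$$

where $C$ depends only on $Q$ and an upper bound for $\tau$. On bounded sets it follows that $|N(f)|\le C\|f\|^2e^{-2\nu|\phi|}$.

On such sets $\tau$ and $\eta$ are uniformly Lipschitz. The functions $\theta$ and $w$ are equicontinuous, being convolutions of uniformly bounded functions with kernels from a compact subset of $L^1$. The Arzelà–Ascoli theorem and the faster decay of $N(f)$ give compactness in $X_\nu$. Continuity follows from the formulas.

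Let $f$ be a nonzero fixed point. Insert the identities

$$f=-\theta''+\kappa^2\theta,\qquad Pf=w-(\kappa\cot\kappa)\theta,\qquad D_\beta(\kappa)=\alpha$$

into $(\beta-P)f=N(f)-\beta tp'$. The result is

$$\beta\theta''=-(\cosh\tau+\alpha\eta e^{-\tau})w+\alpha e^{-2\tau}\sin\theta+\beta tp'. \tag{4.3}$$

This is the derivative of (3.1). Both sides of (3.1) vanish at infinity, so (3.1) holds.

Initially $\theta\in H^2(\mathbb R)$. If $\theta\in H^m$ with $m\ge2$, then $\tau'=-\Lambda\theta$ gives $\tau\in H^m$. It follows that $\eta\in H^{m+1}$, and then (3.1) gives $\theta\in H^{m+1}$. So all three functions lie in every $H^m$.

Extend $\theta$ and $\tau$ to $S$ by the multipliers $\sinh k\psi/\sinh k$ and $\cosh k\psi/\cosh k$, respectively. The relation $\tau'=-\Lambda\theta$ gives the Cauchy–Riemann equations. Sobolev embedding gives smoothness on $\bar S$ and decay of all derivatives. The function $\eta$ agrees with (1.1), since the two have the same derivative and the same limit. Finally $\theta>0$ and $w>0$ on $(0,\infty)$, because $f\ne0$. ∎

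The fixed points of $T_0$ do not depend on the choice of $\nu$. Indeed, if $f\in X_\nu$ is one, then $N(f)\in X_{2\nu}$, so $f\in X_{\nu'}$ whenever $\nu'\le2\nu$ and $\nu'<\kappa$. By iteration, $f\in X_{\nu'}$ for all $\nu'<\kappa$.

## 5. Compactness through the flow force

**Proposition 5.1.** *The set $\Sigma$ of all $(\alpha,\beta,t,f)$ with $(\alpha,\beta)\in Q$, $t\ge0$, $f\in\mathcal K\setminus\{0\}$, $\sup Gf\le\pi$ and $f=T_t(f)$ is bounded.*

*Proof.* Constants in this proof may depend on $Q$ and $\nu$.

**Step 1: pointwise bounds.** The Neumann series shows that $f\ge-tp'$ on $(0,\infty)$. Hence
$$\pi\ge\theta(1)\ge t\,G(-p')(1).$$
The last factor is positive and continuous on $Q$, so $t\le C$. Lemma 3.2 now bounds $\tau$ and $\theta_\phi=\tau_\psi$ on $\bar S$.

By (4.3), $\|\theta''\|_\infty\le C(1+\|w\|_\infty)$. Splitting the integral in (2.2) at $s=\delta$ gives $\|w\|_\infty\le\delta\|\theta''\|_\infty+C_\delta$. Taking $\delta$ small, we obtain $\|w\|_\infty\le C$.

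Also $\partial_\phi\int_0^1\tau\,d\psi=-\theta(\phi)$, so

$$\int_0^\infty\theta(\phi)\,d\phi\le\tau_0\le C. \tag{5.1}$$

**Step 2: there is no plateau.** We claim that $\eta(\phi)\to0$ as $\phi\to\infty$, uniformly on $\Sigma$. Otherwise there are solutions and points $\phi_n\to\infty$ with $\eta_n(\phi_n)\ge\varepsilon>0$. We may assume that the parameters converge.

Divide $[\phi_n/2,\phi_n]$ into $\lfloor\sqrt{\phi_n}\rfloor$ equal intervals. By (5.1), the integral of $\theta_n\ge0$ over one of them tends to zero. Let $s_n$ be its midpoint. The lengths of these intervals tend to infinity and the $\theta_n$ are uniformly Lipschitz. So $\theta_n(s_n+\cdot)\to0$ locally uniformly on the surface, and by the Poisson formula also in $S$.

By Montel's theorem, a subsequence of $\omega_n(s_n+\cdot)$ converges locally uniformly in $S$ to a real constant, which we write as $-\log h$. The bound on $\tau_\psi$ extends the convergence of $\tau_n$ to the surface. Integrating in $\psi$, we find that

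$$\eta_n(s_n+\cdot)\to1-h,\qquad \Phi_n(s_n+\cdot)\to\frac{(1-h)^2}{h}$$

pointwise and boundedly. Since $\eta_n$ is nonincreasing and $s_n\le\phi_n$, we have $1-h\ge\varepsilon$.

Now integrate (3.1) over $(s_n,s_n+1)$, evaluate (3.2) at $s_n$, and pass to the limit. The forcing terms disappear because $s_n\to\infty$. We obtain

$$\frac{1-h^2}{2h}=\alpha h(1-h),\qquad \frac{(1-h)^2}{h}=\alpha(1-h)^2 .$$

The second equation gives $\alpha h=1$. The first then gives $1+h=2h$, contradicting $h\le1-\varepsilon$. This proves the claim.

By Lemma 3.1, $\theta$ also decays uniformly on $\Sigma$. So does $\tau$, because (3.1) gives, for $\phi\ge0$,

$$\sinh\tau(\phi+1)\le\int_\phi^{\phi+1}\sinh\tau\le\beta\theta(\phi+1)+\alpha\eta(\phi).$$

**Step 3: the weighted bound.** Let $\varepsilon>0$. By Step 2 and (4.2), $e^{\nu|\phi|}|N(f)|\le\varepsilon\|f\|$ outside a bounded interval that is independent of the solution. Inside that interval $N(f)$ is bounded by Step 1. Thus

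$$\|f\|\le\|(\beta-P)^{-1}\|\,(\varepsilon\|f\|+C_\varepsilon).$$

Taking $\varepsilon$ small bounds $\|f\|$. ∎

## 6. Existence

We use the fixed point index of compact maps on bounded, relatively open subsets of a cone [3, §11]. The index is additive. It is zero when there is no fixed point, and it is one for a constant map with value in the set.

We also use the Leray–Schauder continuation principle in the following form. Let $I$ be a compact interval and let $U\subset I\times\mathcal K$ be bounded and relatively open. Let $T:\bar U\to\mathcal K$ be continuous and compact, with no fixed point on the relative boundary. Then the index is the same on every slice of $U$. If it is nonzero, a compact connected set of fixed points projects onto $I$.

**Proposition 6.1.** *For every $(\alpha,\beta)\in\mathcal R$, the map $T_0$ has a nonzero fixed point. If $B\ge4/\pi^2$ is fixed and $I\subset(0,1)$ is a compact interval, the nonzero fixed points $(F,f)$ with $F\in I$ form a compact set. This set has a connected subset projecting onto $I$.*

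*Proof.* By Lemma 4.1, choose $r>0$ such that, throughout $Q$, the bound $\|f\|\le r$ implies $\sup Gf<\pi$ and $\|T_0(f)\|\le\|f\|/2$. The linear homotopy to the zero map shows that $T_0$ has index $1$ on $\{f\in\mathcal K:\|f\|<r\}$.

Choose $M>r$ larger than the bound in Proposition 5.1, and put

$$V=\{f\in\mathcal K:\ \|f\|<M,\ \sup Gf<\pi\}.$$

Every fixed point of $T_t$ in $\bar V$ has $\|f\|<M$ and, by Lemma 3.1, $\sup Gf\le3\pi/5$. So none lies on $\partial V$. By Proposition 5.1 there are none at all for large $t$. Hence $T_0$ has index $0$ on $V$, and index $-1$ on $V\cap\{\|f\|>r\}$. This gives a nonzero fixed point.

For the remaining assertions take $Q=\{(F^{-2},BF^{-2}):F\in I\}$. The nonzero fixed points satisfy $r\le\|f\|\le M$, so they form a compact set by Lemma 4.1. Now apply the continuation principle to

$$U=\{(F,f)\in I\times\mathcal K:\ r<\|f\|<M,\ \sup Gf<\pi\}.\qquad∎$$

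By Lemmas 4.1 and 3.1, these fixed points give monotone solitary waves.

## 7. Nonexistence, and proofs of Theorems 1 and 3

**Lemma 7.1.** *Consider a solitary wave for which $\eta$ does not change sign. Suppose that $0<\mu<\pi$ and that $\alpha-D_\beta\ge\delta>0$ on $[0,\mu]$. Then*

$$\big(\alpha-D_\beta(\mu)\big)\int_{\mathbb R}e^{\mu|\phi|}|\eta|\le C,$$

*where $C$ depends only on the wave and on $\delta$.*

*Proof.* The harmonic extension of $\eta$ is $\psi-y$, so

$$\Lambda\eta=1-e^{-\tau}\cos\theta. \tag{7.1}$$

For large $|\phi|$, (7.1) and (1.1) give

$$\Lambda\eta=\frac{2\sinh\tau}{1+e^\tau}-\eta'\tan\frac\theta2,\qquad \theta'=-\frac{e^\tau(\eta''+\tau'\eta')}{\cos\theta}.$$

Substitute $\sinh\tau=\beta\theta'+\alpha\eta e^{-\tau}$ and use a cutoff. We obtain, on all of $\mathbb R$,

$$\mathcal M\eta:=\alpha\eta-\beta\eta''-\Lambda\eta=c_0\eta+c_1\eta'+c_2\eta''+\rho. \tag{7.2}$$

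Here $\rho\in C_c^\infty$, and the $c_j$ are smooth and tend to zero at infinity together with their derivatives.

For $0<\varepsilon\le1$ and $n\in\mathbb Z$, set

$$\ell(\phi)=-\mu\tanh\big(\varepsilon(\phi-n)\big),\qquad \chi(\phi)=\exp\int_0^\phi\ell .$$

Then $\chi$ is a positive Schwartz function. It satisfies $\chi\le e^{\mu|\phi|}$, and $|\chi'|+|\chi''|\le C\chi$ with an absolute constant. Since $|\ell|\le\mu$ and $|\ell'|\le\pi\varepsilon$,

$$\Big|\frac{\chi(\phi+s)}{\chi(\phi)}-e^{\ell(\phi)s}\Big|\le\frac\pi2\,\varepsilon s^2e^{\mu|s|}.$$

The right side is integrable against $J$, because $\mu<\pi$. So (2.2) gives

$$\Lambda\chi=\big(\ell\cot\ell+O_\mu(\varepsilon)\big)\chi, \tag{7.3}$$

uniformly in $\phi$ and $n$. Also $\chi''=(\ell^2+\ell')\chi$. For $\varepsilon$ small, depending on $\mu$, $\beta$ and $\delta$, it follows that

$$\mathcal M\chi\ge\tfrac12\big(\alpha-D_\beta(\ell)\big)\chi .$$

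Multiply (7.2) by $\chi$ and integrate by parts, using that $\Lambda$ is symmetric by (2.2). Since $\eta$ has one sign,

$$\frac12\int\big(\alpha-D_\beta(\ell)\big)\chi|\eta|\le\int E\,\chi|\eta|+C .$$

Here $E$ is bounded and tends to zero at infinity, and neither $E$ nor $C$ depends on $\mu$, $\varepsilon$ or $n$.

Outside a fixed interval $E\le\delta/4$, and that part of the integral can be absorbed on the left. Inside the interval we use $\chi\le e^{\pi|\phi|}$. Hence
$$\int\big(\alpha-D_\beta(\ell)\big)\chi|\eta|\le C.$$
As $n\to\pm\infty$, we have $\ell\to\pm\mu$ and $\chi\to e^{\pm\mu\phi}$ pointwise. Fatou's lemma completes the proof. ∎

**Proof of Theorem 3.** If $\eta$ has one sign, Lemma 7.1 applies to every $\mu\in(0,\pi)$ with the same $\delta$. Since $D_\beta(\mu)\to-\infty$ as $\mu\uparrow\pi$, it forces $\eta\equiv0$. Then $y=\psi$ and $\omega\equiv0$, a contradiction.

If $B<4/\pi^2$ and $F^2=2B$, then $\beta=1/2$ and $\alpha>\pi^2/8=\sup_{[0,\pi)}D_{1/2}$. ∎

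**Proof of Theorem 1.** Existence on $\mathcal R$ was proved in Section 6.

Conversely, take a monotone wave. Lemma 3.1 gives $\alpha>1$. Suppose that $\alpha>\max_{[0,\pi/2]}D_\beta$. Lemma 7.1 with $\mu=\pi/2$ then gives $\int e^{\mu|\phi|}\eta<\infty$. Since $\tau>0$, (7.1) shows that $\Lambda\eta>0$.

Use the same test functions $\chi$. As $\mu\cot\mu=0$, Fatou's lemma, (7.3) and dominated convergence give

$$0<\int e^{\mu\phi}\Lambda\eta\le\liminf_{n\to\infty}\int\eta\,\Lambda\chi\le C\varepsilon\int e^{\mu\phi}\eta .$$

This is impossible for small $\varepsilon$. Hence $(\alpha,\beta)\in\mathcal R$.

The bounds (1.3) now follow from Lemmas 3.1 and 3.3. They imply $\sin^2(\theta/2)<(1-F^2)^2/(4B)$. If $(1-F^2)^2\le2B$, then $|\theta|<\pi/2$. So the surface is a graph, and Lemma 2.1 applies. This condition clearly holds when $B\ge1/2$. When $\beta\le1/2$, it follows from $F^2\ge8/\pi^2$ and $B\ge1/4$. ∎

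## 8. Proof of Theorem 2

Fix $B\ge4/\pi^2$. We use two standard facts about compact metric spaces [18, Chapter V].

1. Points in different components can be separated by a partition of the space into two closed sets.
2. If $U$ is a proper open subset of a compact connected space, the closure of each component of $U$ meets the complement of $U$.

### (a) The global branch

Let $\mathcal S$ be the set of pairs $(F,\omega)$ arising from nonzero fixed points of $T_0$. By the maximum principle, $\omega\in C_0(\bar S)$ depends continuously on $(F,f)$. By Proposition 6.1, the part of $\mathcal S$ over any compact interval $I\subset(0,1)$ is compact and contains a connected set projecting onto $I$.

As $F\to1$, Lemma 3.1 gives $\eta_0\to0$ and $\|\theta\|_\infty\to0$, uniformly on $\mathcal S$. We also have

$$\eta_0=\int_0^1\big(1-e^{-\tau(0,\psi)}\big)d\psi,\qquad \tau\ge0,\qquad|\tau_\psi|\le C_0,$$

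which forces $\tau_0\to0$. Thus $(F,\omega)\to o:=(1,0)$.

Adjoin to $\mathcal S\cup\{o\}$ a point $\infty$, whose basic neighbourhoods are $\{\infty\}\cup\{F<\varepsilon\}$. The result is a compact metrisable space $Z$.

A partition of $Z$ into two closed sets separating $o$ from $\infty$ would separate $\{F>1-\varepsilon\}$ from $\{F<\varepsilon\}$ for some $\varepsilon>0$. This contradicts Proposition 6.1. By fact 1, $o$ and $\infty$ lie in one component $Z_0$.

By fact 2, the component of $o$ in $Z_0\setminus\{\infty\}$ has $\infty$ in its closure. It therefore contains a wave for every $F\in(0,1)$.

### (b) The slow limit

Write $q=e^\tau$ on the surface. Equations (3.2) and (1.2) become

$$F^2\Phi=\eta^2-4B\sin^2\frac\theta2,\qquad B\,\frac{d\theta}{ds}=\frac{F^2}{2}(q^2-1)-\eta. \tag{8.1}$$

Since $\Phi_\psi\le e^\tau$ and $|\tau_\psi|\le C_0$, we have $\Phi\le e^{C_0}q$ on the surface. By (1.3), $\eta_0=1-O(F^2)$.

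The function $\Phi$ decreases along the right half of the surface. So, for small $F$, the set where $F^2\Phi\ge F^{1/2}$ is an interval $0\le s\le s_F$. On it $q\ge e^{-C_0}F^{-3/2}$. By (8.1), $d\theta/ds\ge c_B/F$ there, for some $c_B>0$. As $0\le\theta<\pi$, we conclude that $s_F=O(F)$.

Let $\Theta(u)=2\arcsin\big(u/(2\sqrt B)\big)$. This function is Lipschitz on $[0,1]$, because $2\sqrt B>1$. For $s\ge s_F$, the first equation in (8.1) gives

$$0\le\eta-2\sqrt B\sin\frac\theta2\le F^{1/4},\qquad\text{and so}\qquad|\theta-\Theta(\eta)|\le CF^{1/4}.$$

Hence $\theta-\Theta(\eta)\to0$ in $L^1_{\rm loc}([0,\infty),ds)$.

Now $d\eta/ds=-\sin\theta$. By Gronwall's inequality, $\eta$ converges locally uniformly to the solution of
$$\frac{d\eta_*}{ds}=-\sin\Theta(\eta_*),\qquad \eta_*(0)=1.$$
This is the function stated in the theorem. Since $dx/ds=\cos\theta$ and $\cos\Theta(u)=1-u^2/(2B)$, we also have $x\to x_*$ locally uniformly. The limit curve leaves the bed at the angle $\Theta(1)=\arccos(1-\frac1{2B})$.

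### (c) Overturning and the trapped bubble

Let $B<1/2$, and define

$$m(\omega)=\inf_{\phi>0}\frac{x(\phi)}{\phi}=\inf_{\phi>0}\frac1\phi\int_0^\phi e^{-\tau}\cos\theta .$$

This is continuous in the uniform norm, and $m=1$ at $o$. The quotient $x(\phi)/\phi$ has positive limits as $\phi\to0$ and as $\phi\to\infty$. So the infimum is attained whenever $m\le0$. Monotone waves with $m>0$ are physical by Lemma 2.1.

Since $dx_*/ds=1-1/(2B)<0$ at $s=0$, part (b) shows that $m<0$ for all monotone waves with sufficiently small $F$.

Let $\mathcal C_+$ be the component of $o$ in the open subset $\{m>0\}$ of $Z_0\setminus\{\infty\}$. Apart from $o$, it consists of physical monotone waves. By fact 2, its closure in $Z_0$ contains a point outside $\{m>0\}$. That point is not $\infty$, because $m<0$ near $\infty$. It is therefore a monotone wave with $m=0$.

For this wave $x\ge0$ on $(0,\infty)$, and $x$ has a first positive zero $\phi_*$. By symmetry $z(\phi_*+i)=z(-\phi_*+i)$. The two sides of the surface touch at this point, and the arc $|\phi|\le\phi_*$ is a closed curve enclosing a bubble.

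Finally, $\int_0^{\phi_*}e^{-\tau}\cos\theta=0$, and the integrand is positive at $\phi=0$. So $\cos\theta<0$ somewhere on the surface. The same holds for all sufficiently nearby waves in $\mathcal C_+$, which are therefore overhanging. ∎
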